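\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{quoted}{Theorem}
\newtheorem{main}{Theorem}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\OO}{\mathscr O}
\newcommand{\UU}{\mathcal U}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Isom}{\mathrm{Isom}}
\newcommand{\RG}{R\Gamma}
\newcommand{\iso}{\xrightarrow{\sim}}

\title{Anabelian behaviour of $p$-adic affinoid spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that connected smooth affinoid spaces over an algebraically closed non-archimedean field of mixed characteristic are \emph{anabelian} in every positive dimension: each outer isomorphism between their profinite \'etale fundamental groups comes from a unique isomorphism of spaces. No Galois action, hyperbolicity or algebraicity is assumed, and the base field is recovered together with the space. The same method shows that every connected smooth rigid space of positive dimension over such a field is determined by its \'etale topos.

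\bigskip
\textbf{Keywords:} Anabelian geometry, affinoid spaces, \'etale fundamental group, \'etale topos, Hodge--Tate map, stationary phase.
\end{abstract}

\tableofcontents

\section*{Introduction}

This article deals with the following problem:
\begin{center}
\textit{How much of a $p$-adic analytic space is visible in its geometric fundamental group?}
\end{center}
For an algebraic curve in characteristic zero, the geometric \'etale fundamental group depends only on the genus and the number of cusps. Mochizuki's proof of Grothendieck's conjecture over $p$-adic fields \cite{Mzk1} therefore relies on the action of the Galois group of the base. So does the absolute version, which Mochizuki and Tsujimura deduce from resolution of non-singularities \cite{MT}.

\bigskip
Over an algebraically closed $p$-adic field, anabelian results have been obtained with Andr\'e's \emph{tempered} fundamental group \cite{And}, a finer invariant whose profinite completion is the \'etale group. For a hyperbolic algebraic curve it determines the graph of the stable reduction (Mochizuki \cite{Mzk2}). For Mumford curves it determines the metric of this graph and, over $\overline{\Q}_p$, the Berkovich topological space (Lepage \cite{Lep1,Lep2}). In genus $0$ over $\overline{\Q}_p$ it determines the moduli of the curve (Tsujimura \cite{Tsu}).

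\bigskip
\textbf{Spaces which are not algebraic.} Gaulhiac extended this programme to analytic curves. He reconstructed the skeleton for a large class of them \cite{Gau1}, then asked whether the tempered group of an annulus determines its length, and proved:

\begin{quoted}[\cite{Gau2}, Th\'eor\`eme 1]
If two annuli of finite length over an algebraically closed complete field of mixed characteristic $(0,p)$ have isomorphic tempered groups, their lengths differ by less than $2p/(p-1)$.
\end{quoted}

On the profinite side, Sa\"idi \cite{Sai} showed that the maximal pro-$p$ and prime-to-$p$ quotients of the geometric fundamental group of a smooth affinoid curve are free. These quotients thus remember very little. We ask about the full profinite group, in any dimension:
\begin{center}
\textit{Does the \'etale fundamental group of a smooth affinoid determine its ring of functions?}
\end{center}

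\textbf{Results.} A \emph{base field} is an algebraically closed complete non-archimedean field of mixed characteristic $(0,p)$, normalised by $|p|=p^{-1}$. Affinoid means strictly affinoid, and smooth means smooth as a rigid space (quasi-smooth for Berkovich).

A character $\chi:\pi_1(Y)\to\Z_p$ of a smooth space $Y$ has a Hodge--Tate form $\omega_\chi\in\Omega^1(Y)$, equal to $df/f$ when $\chi$ is the Kummer character of a unit $f$. For a prime $\ell\neq p$, the reduction of $\chi$ modulo $p^n$ also defines a rank one local system $L_n(\chi)$ with coefficients of characteristic $\ell$. Our starting point is that these local systems count the zeros of $\omega_\chi$.

\begin{main}\label{T0}
Let $Y$ be a smooth quasi-compact separated space of pure dimension $d\geq1$ over a base field. If the zero scheme of $\omega_\chi$ is finite and reduced, then for all large $n$
$$\sum_i\dim H^i(Y,L_n(\chi))=\#\{y\in Y:\ \omega_\chi(y)=0\}.$$
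\end{main}

From this we obtain a positive answer to the question above. An isomorphism $(k_1,X_1)\iso(k_2,X_2)$ consists of an isometric isomorphism of base fields and an isomorphism of analytic spaces above it.

\begin{main}\label{T1}
Let $X_1$ and $X_2$ be connected smooth affinoid spaces of positive dimension over base fields $k_1$ and $k_2$. Then the natural map
$$\Isom\big((k_1,X_1),(k_2,X_2)\big)\longrightarrow \Isom\big(\pi_1(X_1),\pi_1(X_2)\big)/\mathrm{Inn}\,\pi_1(X_2)$$
is bijective. Here the right-hand side consists of the outer isomorphisms of profinite groups.
\end{main}

The residue characteristics, the fields and the dimensions are not assumed to agree. As far as we know, the theorem is new already for the closed unit disc, whose fundamental group turns out to determine the base field. For affinoid annuli it answers Gaulhiac's question. The hypotheses matter: the closed disc is simply connected in residue characteristic $0$, and so is projective space in any characteristic. We do not treat the fundamental groups of singular affinoids, or of non-compact spaces such as open annuli. There is however a statement for all smooth spaces, proper or not.

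\begin{main}\label{T2}
Let $X_1$ and $X_2$ be connected smooth rigid spaces of positive dimension over base fields $k_1$ and $k_2$. Every equivalence between their \'etale topoi is induced, up to isomorphism, by a unique isomorphism $(k_1,X_1)\iso(k_2,X_2)$.
\end{main}

This is an analytic counterpart, over an algebraically closed field, of the theorems of Voevodsky \cite{Voe} and Carlson--Haine--Wolf \cite{CHW} for schemes over finitely generated fields. It contrasts with the perfectoid case, where a space and its tilt have the same \'etale topos.

\bigskip
\textbf{Method.} By Achinger's theorem \cite{Ach}, affinoids are $K(\pi,1)$ spaces. So the number in Theorem \ref{T0} can be read on the group, for every finite covering. We show that a form is small, up to a constant \emph{independent of the covering}, exactly when adding it never changes a generic number of zeros. The group therefore knows the norm of $\omega_\chi$ up to a bounded factor. Completing the space of characters gives the Banach space of $1$-forms on the universal covering, and an identity in its group cohomology gives multiplication by functions.

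Several ideas have antecedents. Hodge--Tate theory is the source of differential forms in \cite{Mzk1}. On curves, Lepage \cite{Lep2} used zeros of $\omega_\chi$ to produce points of positive genus in the $\mu_{p^n}$-torsors of large level. Theorem \ref{T0} is a principle of stationary phase, close in spirit to Ramero's analytic Fourier transform \cite{Ram}. Lemma \ref{dense} adapts an approximation argument of Colmez \cite{Col}. Proposition \ref{ring} was suggested by Fontaine's theorem that continuous Galois-equivariant $\Q_p$-linear endomorphisms of $\C_p$ are scalars \cite{Fon}.

\section{Smooth analytic spaces}

Let $k$ be a base field, with ring of integers $k^\circ$ and residue field $\widetilde k$. We fix a generator of $\Z_p(1)$ and use it also for extensions of $k$. Rigid spaces are regarded as adic spaces \cite{Hub}. We write $\|\cdot\|_Y$, or $\|\cdot\|$, for the supremum norm on $Y$, and $D(r)$ for the closed disc of radius $r\in|k^\times|$.

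\subsection{Frames and coverings}

\begin{defi}
A \emph{framed space} is a connected, quasi-compact, separated, smooth space $X$ of dimension $d\geq1$, with functions $a_1,\dots,a_N$ of norm $\leq p^{-2}$ and vector fields $\partial_1,\dots,\partial_N$ such that
$$\alpha=\sum_j\langle\alpha,\partial_j\rangle\,da_j$$
for every local $1$-form $\alpha$. If $Y$ is quasi-compact and \'etale over $X$, and $\alpha\in\Omega^1(Y)$, we put $\|\alpha\|_Y=\max_j\|\langle\alpha,\partial_j\rangle\|_Y$.
\end{defi}

Every connected smooth affinoid of positive dimension has a frame, because its module of differentials is projective and generated by finitely many exact forms. Frames pull back along \'etale maps. Two frames define equivalent norms, with constants independent of $Y$. Non-affinoid framed spaces are needed only for Theorem \ref{T2}.

Let $X$ be framed, with universal pro-finite \'etale covering $X_\infty$ and group $G=\pi_1(X)$. An open subgroup $H$ corresponds to a covering $X_H$. Put
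$$A_H=\OO(X_H),\quad \Omega_H=\Omega^1(X_H),\quad A_\infty=\bigcup_HA_H,\quad\Omega_\infty=\bigcup_H\Omega_H.$$
Let $B$ and $M$ be the completions of $A_\infty$ and $\Omega_\infty$. The ring $A_\infty$ is a domain. The frame identifies $\Omega_\infty$ with the image of a projector of rank $d$ on $A_\infty^N$, with entries in $A_G$, and $M$ with the image of the same projector on $B^N$.

\begin{lem}\label{dense}
The exact forms $df$, for $f\in A_\infty$, are dense in $\Omega_\infty$.
\end{lem}

\begin{proof}
It suffices to approximate $b\,da$, where $a,b\in A_H$ and $\|b\|\leq1$. Let $\varpi\in k$ and let $q$ be a power of $p$, with $|q|<|\varpi|<1$. The equation $x^q+\varpi x=b$ defines a finite covering of $X_H$ on which $|x|\leq1$ and $|qx^{q-1}+\varpi|=|\varpi|$. This covering is \'etale, so there is a solution $x\in A_\infty$. The function $b'=x^q$ satisfies
$$\|b-b'\|\leq|\varpi|,\qquad \|db'\|\leq|q/\varpi|\,\|db\|.$$
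Now $b\,da-d(b'a)=(b-b')\,da-a\,db'$. Choose first $|\varpi|$ small, then $|q|$ small.
\end{proof}

\textbf{Flows.} A vector field $\partial$ on a smooth affinoid $Y$ is a bounded operator on $\OO(Y)$. For small $r$, the homomorphism $f\mapsto\sum_nt^n\partial^nf/n!$ therefore defines a morphism
$$e:Y\times D(r)\longrightarrow Y,\qquad e(y,0)=y,$$
called the \emph{flow} of $\partial$. On the fibres of the projection to $Y$, the form $e^*\alpha$ restricts to $e^*\langle\alpha,\partial\rangle\,dt$. In the same way, $d$ commuting vector fields have a flow $Y\times D(r)^d\to Y$.

\subsection{The differential form of a character}

For a smooth space $Y$, put $E(Y)=\varprojlim_nH^1(Y,\Z/p^n)$. If $Y$ is connected, this is the group of continuous characters $\pi_1(Y)\to\Z_p$. Let $\kappa:\OO(Y)^\times\to E(Y)$ be the Kummer map. We use the following results of Scholze, in which $w$ is the projection from the pro-\'etale site to the \'etale site.

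\begin{itemize}
\item One has $w_*\widehat\OO_Y=\OO_Y$, and there is an $\OO_Y$-linear isomorphism $R^1w_*\widehat\OO_Y\simeq\Omega^1_Y$ sending the image of $\kappa(f)$ to $df/f$ for every local unit $f$ (\cite{Sch2}, 3.23 and 3.24).
\item If $X$ is affinoid, then $X_\infty$ is affinoid perfectoid and $\widehat\OO(X_\infty)=B$ (\cite{Sch1}, proof of 4.9, and 4.10).
\end{itemize}

The first result gives a $\Z_p$-linear map
$$E(Y)\longrightarrow\Omega^1(Y),\qquad\chi\longmapsto\omega_\chi,\qquad\text{with }\ \omega_{\kappa(f)}=df/f.$$
Since the forms $df/f$ locally generate $\Omega^1_Y$, the isomorphism above, and hence this map, commute with pull-backs and with extensions of the base field.

\begin{lem}\label{polydisc}
Let $\chi\in E(D(r)^d)$. There is a power series $f$, with $f(0)=1$ and bounded by $1$ on the open polydisc of radius $r$, such that $\chi=\kappa(f)$ on $D(r')^d$ for all $r'<r$.
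\end{lem}

\begin{proof}
The Picard group of a closed polydisc is trivial. So $\chi\equiv\kappa(f_n)$ modulo $p^n$, where $f_{n+1}=f_ng_n^{p^n}$ and $f_n,g_n$ are units with value $1$ at the origin. Such units have norm $1$, so $|g_n-1|\leq r'/r$ on $D(r')^d$. On this smaller polydisc the products $\prod_{i\geq n}g_i^{p^{i-n}}$ converge. Hence $f=\lim f_n$ exists there, and $f/f_n$ is the $p^n$-th power of a unit.
\end{proof}

Let $X$ be framed. Put $E_H=E(X_H)=\Hom(H,\Z_p)$ and $E_\infty=\varinjlim_HE_H$. Every character becomes divisible by $p$ on an open subgroup, so $E_\infty$ is a $\Q_p$-vector space. \emph{This space and its $G$-action depend only on the group $G$.} The map $\omega:E_\infty\to\Omega_\infty$ is $\Q_p$-linear and $G$-equivariant. We define a seminorm on $E_\infty$ by $\|\chi\|=\|\omega_\chi\|$.

\begin{lem}\label{basic}
Let $X$ be a framed space.
\begin{enumerate}
\item The seminorm is bounded on each $E_H$.
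\item The map $\omega$ identifies the Hausdorff completion of $E_\infty$ with $M$.
\item The residue characteristic is the only prime $l$ for which $\Hom(G,\Z/l)$ is infinite.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Cover $X_H$ by finitely many affinoids, and choose $r$ such that the flows of all the $\partial_j$ on them are defined on $D(r)$. Apply Lemma \ref{polydisc} to the pull-back of $\chi\in E_H$ along the flow line of $\partial_j$ through a rigid point $y$. We get $|\langle\omega_\chi,\partial_j\rangle(y)|=|f'(0)|\leq1/r$.

(2) For $f\in A_\infty$ and large $m$, the form of $p^{-m}\kappa(\exp(p^mf))$ is $df$. Apply Lemma \ref{dense}.

(3) For $l\neq p$ the group $H^1(X,\Z/l)$ is finite (\cite{Ber2}, 1.1.1). If $\Hom(G,\Z/p)$ were finite, $E_G$ would be a finitely generated $\Z_p$-module. But $\omega(E_G)$ contains $k^\circ da_j$ for all $j$, and some $da_j$ is non-zero.
\end{proof}

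\begin{lem}\label{cocycles}
Let $X$ be a framed space and $H$ an open subgroup of $G$.
\begin{enumerate}
\item One has $M^H=\Omega_H$.
\item Let $\chi_i\in E_H$ and $\alpha_i\in\Omega_H$ be finite families. If $h\mapsto\sum_i\chi_i(h)\alpha_i$ is a coboundary with values in $M$, then $\sum_i\omega_{\chi_i}\otimes\alpha_i=0$ as a section of $\Omega^1\otimes_\OO\Omega^1$.
\item Let $a\in A_H$ with $\|a\|\leq p^{-2}$, and put $\chi=\kappa(\exp a)$ and $\chi'=\kappa(\exp(a^2))$. Then $h\mapsto\chi'(h)-2a\chi(h)$ is a coboundary with values in $B$.
\end{enumerate}
\end{lem}

\begin{proof}
The ring $B$ embeds equivariantly in $\widehat\OO(X_\infty)$. The Cartan--Leray sequence of the $H$-torsor $X_\infty\to X_H$ gives $\widehat\OO(X_\infty)^H=A_H$, which proves (1). It also gives $A_H$-linear maps
$$H^1_{\rm cont}(H,\widehat\OO(X_\infty))\hookrightarrow H^1(X_H,\widehat\OO)\longrightarrow\Omega_H,$$
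whose composite sends a character $\chi$ to $\omega_\chi$. In (2), pairing with $\partial_j$ thus gives $\sum_i\langle\alpha_i,\partial_j\rangle\,\omega_{\chi_i}=0$ for every $j$, as required.

When $X$ is affinoid, the second map is bijective and $\widehat\OO(X_\infty)=B$. Then (3) follows from $d(a^2)=2a\,da$. The general case is obtained from that of the coordinate of $D(p^{-2})$, by pulling back along $a:X_H\to D(p^{-2})$ and a lift of this map to the universal coverings.
\end{proof}

\subsection{Isomorphisms of rings of functions}

\begin{lem}\label{rigid}
\begin{enumerate}
\item Let $X_1,X_2$ be framed spaces over $k_1,k_2$. Every ring isomorphism $u:\OO(X_1)\iso\OO(X_2)$ restricts to an isometry $k_1\iso k_2$ and preserves supremum norms.
\item For a framed space, the only ring automorphism of $A_\infty$ commuting with $G$ is the identity.
\end{enumerate}
\end{lem}

\begin{proof}
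(1) A unit $f$ having roots of all orders satisfies $\kappa(f)=0$. Then $df=0$, so $f$ is constant. Hence $u(k_1)=k_2$. The set of values of a function $a$ at rigid points is the set of constants $c$ such that $a-c$ is not invertible, so $u$ maps it onto the set of values of $u(a)$. These sets are bounded, and contain a disc if $a$ is not constant. Thus $u(k_1^\circ)$ is a bounded subring of $k_2$, and lies in $k_2^\circ$. By symmetry $u(k_1^\circ)=k_2^\circ$. With our normalisation, $u$ is then isometric on $k_1$. The description of the sets of values gives $\|u(a)\|=\|a\|$.

(2) Such an automorphism $u$ preserves each $A_H$. By (1) it is isometric, so it commutes with $\exp$. It acts on $\Z_p(1)$ by some $\varepsilon\in\Z_p^\times$. Applying $u$ to the Kummer cocycle $h(f^{1/p^n})/f^{1/p^n}$ gives $\kappa(u(f))=\varepsilon\kappa(f)$. Taking $f=\exp(p^ma)$, we get $d\,u(a)=\varepsilon\,da$ for all $a\in A_\infty$. Comparing this identity for $a$ and $a^2$ gives $(u(a)-a)\,da=0$. So $u$ fixes all non-constant functions, and therefore all functions.
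\end{proof}

\section{Zeros of forms and torsors}

Fix a prime $\ell\neq p$. For each $n$, let $\Lambda_n=\F_\ell(\mu_{p^n})$ and choose an embedding $\Z/p^n\hookrightarrow\Lambda_n^\times$. An element $\chi\in E(Y)$ then defines a rank one local system $L_n(\chi)$ over $\Lambda_n$. Put
$$b_n(Y,\chi)=\sum_i\dim_{\Lambda_n}H^i(Y,L_n(\chi)).$$
In this section all spaces $Y$ are smooth, quasi-compact and separated. Their cohomology may be computed on the associated Berkovich spaces (\cite{Hub}, \S8.3). There, the stalks of higher direct images are the cohomology groups of the geometric fibres, and the K\"unneth formula holds (\cite{Ber1}, 5.3.1 and \S7.7). Recall also that, with coefficients $\Lambda_n$, a closed disc has the cohomology of a point, and the compactly supported cohomology of an open disc has total dimension one.

\subsection{Torsors on a disc}

Let $\rho=p^{-1/(p-1)}$. The exponential series converges on $D(r)$ if and only if $r<\rho$.

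\begin{lem}\label{disc}
Let $c\in k$ with $|c|r<\rho$, and let $L=L_n(\kappa(\exp ct))$ on $D(r)$. If $|c|r<p^{-n}\rho$, then $L$ is constant and $\RG(D(r),L)=\Lambda_n$. Otherwise $\RG(D(r),L)=0$.
\end{lem}

\begin{proof}
The sheaf $L$ is constant exactly when $\exp(ct/p^n)$ converges on $D(r)$, that is, when $|c|r<p^{-n}\rho$. Suppose that it is not constant, so that $H^0=0$. The function $\exp ct$ identifies $D(r)$ with the disc $|z-1|\leq|c|r$. The torsor defining $L$ is the inverse image of this disc under the polynomial $z^{p^n}$, so it is a disjoint union of closed discs. As $L$ is a direct summand of the direct image of the constant sheaf on the torsor, its higher cohomology vanishes.
\end{proof}

\subsection{Localisation at the zeros}

\begin{prop}\label{vanish}
If $\omega_\chi$ has no zero on $Y$, then $\RG(Y,L_n(\chi))=0$ for all large $n$.
\end{prop}

\begin{proof}
By Mayer--Vietoris we may assume $Y$ affinoid. There is then a vector field $\partial$ with $\langle\omega_\chi,\partial\rangle=1$. Let $e:Y\times D(r)\to Y$ be its flow, and fix $r'<\min(r,\rho)$.

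A geometric fibre of the projection to $Y$ is a disc of radius $r$ over a base field containing $k$. On this disc the form of $e^*\chi$ is $dt$. By Lemma \ref{polydisc}, $e^*\chi=\kappa(\exp t)$ on the subdisc of radius $r'$. Suppose that $p^{-n}\rho\leq r'$, a condition which does not depend on the fibre. Lemma \ref{disc} shows that the derived direct image of $e^*L_n(\chi)$ under the projection $Y\times D(r')\to Y$ is zero. So the middle term of
$$\RG(Y,L_n(\chi))\xrightarrow{\ e^*\ }\RG(Y\times D(r'),e^*L_n(\chi))\xrightarrow{\ t=0\ }\RG(Y,L_n(\chi))$$
vanishes. The composite is the identity, whence the result.
\end{proof}

\begin{coro}\label{local}
If a quasi-compact open subset $V$ of $Y$ contains the zero locus of $\omega_\chi$, then $b_n(Y,\chi)=b_n(V,\chi)$ for all large $n$.
\end{coro}

\begin{proof}
The closed set $Y\setminus V$ is quasi-compact, so it lies in a quasi-compact open set $V'$ on which $\omega_\chi$ has no zero. Apply Proposition \ref{vanish} to $V'$ and $V\cap V'$, and use Mayer--Vietoris.
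\end{proof}

\subsection{Counting the zeros}

We say that a $1$-form is \emph{non-degenerate} if its zero scheme is finite and reduced, possibly empty.

\begin{proof}[Proof of Theorem \ref{T0}]
Choose disjoint small polydiscs around the zeros. By Corollary \ref{local}, it suffices to prove $b_n(U,\chi)=1$ for each of these polydiscs $U$ and large $n$. By Lemma \ref{polydisc} we may assume that $\chi=\kappa(\exp F)$ on $U$, where $F$ vanishes at the centre. The centre is the only critical point of $F$, and its Hessian is invertible.

On $U\times U$, consider the character attached to $F(x)+F(y)$. By the Morse lemma for convergent power series, and since $k$ is algebraically closed of characteristic $0$, this function equals $\sum_{i=1}^ds_it_i$ in suitable coordinates on a polydisc $D(r)^{2d}$ around its critical point. We may take $r^2<\rho$. Corollary \ref{local} and the K\"unneth formula give, for large $n$,
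$$b_n(U,\chi)^2=b_n\big(D(r)^2,\kappa(\exp st)\big)^d.$$

Let $L=L_n(\kappa(\exp st))$, and let $\mathrm{pr}$ be the projection $(s,t)\mapsto s$ of Berkovich spaces. By Lemma \ref{disc}, the stalk of $R\,\mathrm{pr}_*L$ is $\Lambda_n$ in degree $0$ at the points of
$$\Delta=\{s:\ |s|r<p^{-n}\rho\},$$
and is zero elsewhere. For large $n$, $\Delta$ is an open disc inside $D(r)$. Restriction to the section $t=0$, on which $L$ is trivial, identifies $\mathrm{pr}_*L$ with the extension by zero of the constant sheaf on $\Delta$. Hence $\RG(D(r)^2,L)=\RG_c(\Delta,\Lambda_n)$ has total dimension one. It follows that $b_n(U,\chi)=1$.
\end{proof}

\section{The generic number of zeros}

Let $X$ be a framed space. For $c\in(k^\circ)^N$, with reduction $\widetilde c$, put $\theta_c=\sum_jc_j\,da_j$. We study the zeros of a form after perturbation by $\theta_c$.

\subsection{Stability under small perturbations}

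Let $Y$ be quasi-compact, separated and \'etale over $X$.

\begin{lem}\label{open}
The non-degenerate forms are an open subset of $\Omega^1(Y)$.
\end{lem}

\begin{proof}
We may assume $Y$ affinoid. A form $\alpha$ is non-degenerate if and only if the functions $\langle\alpha,\partial_j\rangle$ and the $d\times d$ minors of the matrix $(\partial_i\langle\alpha,\partial_j\rangle)$ generate the unit ideal. In a Banach algebra this is an open condition.
\end{proof}

\begin{prop}\label{stable}
Let $\alpha\in\Omega^1(Y)$. There are an integer $\nu_Y(\alpha)\geq0$ and a dense Zariski open set $\UU(\alpha)\subset\A^N_{\widetilde k}$ such that, for every $\sigma\in\Omega^1(Y)$ with $\|\sigma\|_Y<1$:
\begin{enumerate}
\item whenever $\widetilde c\in\UU(\alpha)$, the zero scheme of $\alpha+\sigma+\theta_c$ is finite of length $\nu_Y(\alpha)$;
\item among these $c$, those for which $\alpha+\sigma+\theta_c$ is non-degenerate form a dense open set for the metric topology.
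\end{enumerate}
\end{prop}

\begin{proof}
Using a finite affinoid covering and inclusion--exclusion, we may assume $Y$ affinoid. Let $I\subset Y\times D(1)^N$ be the closed subspace defined by $\alpha(y)+\theta_c(y)=0$. Since the $da_j$ generate $\Omega^1_Y$, it is an affinoid domain in an affine bundle of rank $N-d$ over $Y$. So $I$ is smooth of pure dimension $N$, or empty.

Let $\pi:I\to D(1)^N$ be the projection. The reduction $\widetilde I$ is an affine $\widetilde k$-scheme of finite type and of dimension at most $N$. Hence $\widetilde\pi$ is finite over a dense open set $\UU(\alpha)=\{\widetilde P\neq0\}$, where $P\in k^\circ[c]$. Put $W=\{|P|=1\}\subset D(1)^N$ and $I_W=\pi^{-1}(W)$. The reductions of these affinoids are $\UU(\alpha)$ and $\widetilde\pi^{-1}(\UU(\alpha))$ (\cite{BGR}, 7.2.6). In particular $W$ is connected.

Write $\sigma=\sum_jb_j\,da_j$ with $\|b_j\|<1$, and consider
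$$\Pi:I_W\times D(1)\longrightarrow W\times D(1),\qquad(y,c,t)\longmapsto(c-t\,b(y),\,t).$$
Its reduction is $\widetilde\pi\times\mathrm{id}$, which is finite. So $\Pi$ is finite (\cite{BGR}, 6.3.5, Theorem 1). Its source and target are smooth of the same pure dimension, so it is flat, and its degree is constant.

The fibre of $\Pi$ over $(c,t)$ is the zero scheme of $\alpha+t\sigma+\theta_c$. Taking $t=0$ shows that the degree does not depend on $\sigma$. Taking $t=1$ gives (1). The map at $t=1$ is finite and flat with reduced source, in characteristic $0$. It is thus \'etale outside a proper closed analytic subset of $W$, which gives (2).
\end{proof}

It follows that
\begin{equation}\label{period}
\nu_Y(\alpha+\sigma)=\nu_Y(\alpha)\qquad\text{if }\|\sigma\|_Y<1.
\end{equation}
Moreover, pull-back along a finite \'etale covering of degree $m$ multiplies $\nu$ by $m$.

\subsection{Boundedness of the periods}

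By (\ref{period}), small forms are periods of $\nu$. We now prove a converse, uniformly in the covering. In this subsection \emph{$X$ is affinoid}. We first construct forms having a zero which survives every perturbation $\theta_c$.

\begin{lem}\label{test}
There is a constant $C\geq\max_j\|da_j\|$ with the following property. For each $x\in X(k)$ there are a connected affinoid neighbourhood $V_x$ and a form $\tau_x\in\Omega^1(X)$ of norm $\leq C$ such that:
\begin{enumerate}
\item $\|f-f(x)\|_{V_x}<1$ for every $f\in\OO(X)$ of norm $\leq1$;
\item $\tau_x+\theta_c$ has a zero in $V_x$ for every $c\in(k^\circ)^N$.
\end{enumerate}
\end{lem}

\begin{proof}
Cover $X$ by finitely many affinoid domains $X'$, on each of which a subfamily $(da_j)_{j\in J}$ is a basis of $\Omega^1$. It suffices to treat the points of one $X'$. The dual vector fields commute; let $e:X'\times D(r)^d\to X'$ be their flow. We have $a_j(e(x,t))=a_j(x)+t_j$ for $j\in J$. So $e(x,\cdot)$ is a section of the \'etale map $(a_j-a_j(x))_{j\in J}$ over $D(r)^d$, and is an open immersion. Fix $r'<r$ and let $V_x$ be the image of $D(r')^d$. Then (1) holds, with the bound $r'/r$.

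On $X'$, write $\theta_c=\sum_{j\in J}b_{c,j}\,da_j$. The norms $\|b_{c,j}\|$ are bounded by a constant $C_0$. Choose $\lambda\in k$ with $|\lambda|r'>C_0$, and put
$$\tau_x=\lambda\sum_{j\in J}(a_j-a_j(x))\,da_j.$$
Its norm on $X$ is bounded independently of $x$. The zeros of $\tau_x+\theta_c$ in $V_x$ correspond to the fixed points of $t\mapsto-b_c(e(x,t))/\lambda$. This self-map of $D(r')^d$ has supremum norm $<r'$. It is therefore a contraction on $k$-points, and has a fixed point.
\end{proof}

\begin{prop}\label{periods}
Let $H$ be an open subgroup of $G$, let $Y=X_H$ and let $\eta\in\Omega_H$. Assume that $\nu_Y(\tau+\eta)=\nu_Y(\tau)$ for all $\tau\in\Omega_H$. Then $\|\eta\|\leq C$, where $C$ is the constant of Lemma \ref{test}.
\end{prop}

\begin{proof}
Suppose that $\|\eta\|>C$. We construct a form $\tau$ with many zeros, concentrated in the region where $\eta$ is large.

For some $j$ we have $\langle\eta,\partial_j\rangle=\lambda g$, with $\lambda\in k$, $|\lambda|>C$ and $\|g\|=1$. Choose $r<1$ in $|k^\times|$ with $|\lambda|r>C$, and put $Y'=\{|g|\leq r\}$. If $\|\tau\|_Y\leq C$, all the zeros of $\eta+\tau+\theta_c$ and of $\eta+\theta_c$ lie in $Y'$. If moreover $\|\tau\|_{Y'}<1$, then the hypothesis and (\ref{period}) give
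\begin{equation}\label{chain}
\nu_Y(\tau)=\nu_Y(\eta+\tau)=\nu_{Y'}(\eta+\tau)=\nu_{Y'}(\eta)=\nu_Y(\eta)=\nu_Y(0).
\end{equation}

Fix $m>\nu_Y(0)$. The reduction $\widetilde Y$ is reduced of pure dimension $d\geq1$, so the set $\{\widetilde g\neq0\}$ has infinitely many closed points. The reduction map is surjective (\cite{BGR}, 7.1.5). We can thus choose $y_1,\dots,y_m\in Y(k)$ with distinct reductions and $|g(y_i)|=1$. By the Chinese remainder theorem there are $f_1,\dots,f_m\in g\,\OO(Y)^\circ$ with $\widetilde f_i(\widetilde y_l)=\delta_{il}$.

Let $x_i\in X$ be the image of $y_i$, and let $V_i$ be the connected component containing $y_i$ of the inverse image of $V_{x_i}$. It is a finite \'etale covering of $V_{x_i}$, so $\nu_{V_i}(\tau_{x_i})\geq1$ by Lemma \ref{test}(2).

Every $f\in\OO(Y)^\circ$ is integral over $\OO(X)^\circ$. By Lemma \ref{test}(1), the reduction of $f|_{V_i}$ is then algebraic over $\widetilde k$. It is constant, since $V_i$ is connected. Therefore
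$$\|f_i-1\|_{V_i}<1,\qquad\|f_l\|_{V_i}<1\quad(l\neq i),\qquad\|f_i\|_{Y'}\leq r<1.$$
In particular the $V_i$ are disjoint. For $q$ a power of $p$, put
$$\tau=\sum_{i=1}^mf_i^{\,q}\,\tau_{x_i}.$$
Then $\|\tau\|_Y\leq C$. As $q$ grows, $f_i^q$ tends uniformly to $1$ on $V_i$, and to $0$ on $Y'$ and on the other $V_l$. For large $q$ we thus have $\|\tau\|_{Y'}<1$ and $\|\tau-\tau_{x_i}\|_{V_i}<1$. By (\ref{period}),
$$\nu_Y(\tau)\geq\sum_i\nu_{V_i}(\tau)=\sum_i\nu_{V_i}(\tau_{x_i})\geq m>\nu_Y(0).$$
This contradicts (\ref{chain}).
\end{proof}

\section{Anabelianity of smooth spaces}

In the next two subsections, $X_1$ and $X_2$ are framed spaces over $k_1$ and $k_2$ whose fundamental groups are identified with one profinite group $G$. By Lemma \ref{basic}(3), the two fields have the same residue characteristic $p$. The space $E_\infty$ is common to both sides. It carries two maps $\chi\mapsto\omega^{(i)}_\chi$ and two seminorms $\|\cdot\|_i$. The other objects attached to $X_i$ also receive an index $i$.

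\subsection{Anabelianity of the seminorm}

\begin{defi}
The identification of fundamental groups is \emph{cohomological} if
$$b_n(X_{1,H},\chi)=b_n(X_{2,H},\chi)$$
for all open subgroups $H$, all $\chi\in E_H$ and all $n$.
\end{defi}

\begin{prop}\label{norm}
If the identification is cohomological and $X_2$ is affinoid, there is a constant $C'$ such that $\|\chi\|_2\leq C'\|\chi\|_1$ for all $\chi\in E_\infty$.
\end{prop}

\begin{proof}
For $i=1,2$, define an additive map
$$\gamma_i:(k_i^\circ)^{N_i}\longrightarrow E_G,\qquad c\longmapsto\kappa\Big(\exp\sum_jc_ja_{i,j}\Big).$$
The form of $\gamma_i(c)$ on $X_i$ is $\theta_c$. Since $\gamma_i$ maps $p^m(k_i^\circ)^{N_i}$ into $p^mE_G$, Lemma \ref{basic}(1) shows that it is continuous for both seminorms. Replace the frame $(a_{1,j},\partial_{1,j})$ by $(p^ma_{1,j},p^{-m}\partial_{1,j})$ with $m$ large. This only rescales $\|\cdot\|_1$, and ensures that
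\begin{equation}\label{small}
\|\gamma_1(c)\|_2<1\qquad\text{for all }c.
\end{equation}

Let $\chi,\eta\in E_H$ with $\|\eta\|_1<1$, and write $\nu$ for the generic number of zeros on $X_{2,H}$. We claim that
\begin{equation}\label{claim}
\nu(\omega^{(2)}_{\chi+\eta})=\nu(\omega^{(2)}_\chi).
\end{equation}
To prove it, we perturb $\chi$ so that it becomes generic on both sides at once. First choose $c_2^0$ with reduction in $\UU(\omega^{(2)}_\chi)\cap\UU(\omega^{(2)}_{\chi+\eta})$, and put $\chi_0=\chi+\gamma_2(c_2^0)$. Then choose $c_1^0$ with reduction in $\UU(\omega^{(1)}_{\chi_0})$. Let $P_i$ be a ball of radius $<1$ around $c_i^0$, with $P_2$ small enough that $\|\gamma_2(c_2-c_2^0)\|_1<1$ for $c_2\in P_2$. For $(c_1,c_2)\in P_1\times P_2$, put
$$\xi=\chi+\gamma_1(c_1)+\gamma_2(c_2)=\chi_0+\gamma_2(c_2-c_2^0)+\gamma_1(c_1).$$
Proposition \ref{stable} applies on each side.
\begin{itemize}
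\item On $X_{1,H}$, the forms of $\gamma_2(c_2-c_2^0)$ and $\eta$ have norm $<1$. So the zero schemes of $\omega^{(1)}_\xi$ and $\omega^{(1)}_{\xi+\eta}$ are finite of the same length. For fixed $c_2$, each is reduced for a dense set of $c_1$.
\item On $X_{2,H}$, by (\ref{small}), the zero schemes of $\omega^{(2)}_\xi$ and $\omega^{(2)}_{\xi+\eta}$ have lengths $\nu(\omega^{(2)}_\chi)$ and $\nu(\omega^{(2)}_{\chi+\eta})$. For fixed $c_1$, each is reduced for a dense set of $c_2$.
\end{itemize}
By Lemma \ref{open}, each of these four forms is non-degenerate on a dense open subset of $P_1\times P_2$. Choose $(c_1,c_2)$ for which all four are. Theorem \ref{T0} and the cohomological hypothesis show that $\omega^{(1)}_\xi$ and $\omega^{(2)}_\xi$ have the same number of zeros, and likewise for $\xi+\eta$. This proves (\ref{claim}).

Now let $\tau\in\Omega_{2,H}$. By Lemma \ref{basic}(2) there are an open subgroup $H'\subset H$ and $\chi\in E_{H'}$ with $\|\tau-\omega^{(2)}_\chi\|<1$. Apply (\ref{claim}) and (\ref{period}) on $X_{2,H'}$, and divide by $[H:H']$. We get $\nu(\tau+\omega^{(2)}_\eta)=\nu(\tau)$. Proposition \ref{periods} gives $\|\eta\|_2\leq C$, with $C$ independent of $H$.

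Thus $\|\eta\|_1<1$ implies $\|\eta\|_2\leq C$ on all of $E_\infty$. Scaling by powers of $p$ gives the result, with $C'=pC$.
\end{proof}

\subsection{Reconstruction of the ring of functions}

Assume that the two seminorms on $E_\infty$ are equivalent. By Lemma \ref{basic}(2), the identity of $E_\infty$ induces a $G$-equivariant $\Q_p$-linear homeomorphism
$$\Phi:M_1\iso M_2,\qquad\Phi(\omega^{(1)}_\chi)=\omega^{(2)}_\chi.$$
By Lemma \ref{cocycles}(1), it maps $\Omega_{1,H}$ onto $\Omega_{2,H}$ for every $H$.

\begin{prop}\label{ring}
Under this assumption, there is a $G$-equivariant ring isomorphism $u:A_{1,\infty}\iso A_{2,\infty}$ such that
$$\Phi(a\alpha)=u(a)\Phi(\alpha)\qquad(a\in A_{1,\infty},\ \alpha\in\Omega_{1,\infty}).$$
\end{prop}

\begin{proof}
First let $a$ be non-constant, of norm $\leq p^{-2}$. Given $\alpha$, choose $H$ fixing $a$ and $\alpha$, and let $\chi,\chi'$ be as in Lemma \ref{cocycles}(3). Then $h\mapsto\chi'(h)\alpha-2\chi(h)a\alpha$ is a coboundary in $M_1$. The characters take values in $\Z_p$, so applying $\Phi$ shows that
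$$h\longmapsto\chi'(h)\Phi(\alpha)-2\chi(h)\Phi(a\alpha)$$
is a coboundary in $M_2$. We have $\omega^{(2)}_\chi=\Phi(da)$ and $\omega^{(2)}_{\chi'}=2\Phi(a\,da)$. Lemma \ref{cocycles}(2) therefore gives
$$\Phi(a\,da)\otimes\Phi(\alpha)=\Phi(da)\otimes\Phi(a\alpha).$$
Since $\Phi(da)\neq0$, some vector field $\partial$ of the frame of $X_2$ satisfies $\langle\Phi(da),\partial\rangle\neq0$. Contracting the first factor with $\partial$, we obtain $\Phi(a\alpha)=u(a)\Phi(\alpha)$, where
$$u(a)=\frac{\langle\Phi(a\,da),\partial\rangle}{\langle\Phi(da),\partial\rangle}\in\mathrm{Frac}(A_{2,\infty})$$
does not depend on $\alpha$. Multiplication by $u(a)$ preserves the projective module $\Omega_{2,\infty}$. Its trace $(\dim X_2)\,u(a)$ lies in $A_{2,\infty}$, and hence so does $u(a)$.

The functions $a$ just considered span $A_{1,\infty}$ over $\Q_p$. So conjugation by $\Phi$ maps the ring $A_{1,\infty}$, acting faithfully on $\Omega_{1,\infty}$, into the ring $A_{2,\infty}$, acting faithfully on $\Omega_{2,\infty}$. This defines an equivariant ring homomorphism $u$. The same argument for $\Phi^{-1}$ provides its inverse.
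\end{proof}

\subsection{Results on fundamental groups}

\begin{thm}\label{precise}
Let $X_1,X_2$ be connected smooth affinoids of positive dimension over base fields $k_1,k_2$, and let $\varphi:\pi_1(X_1)\iso\pi_1(X_2)$ be an isomorphism of profinite groups. There is a unique ring isomorphism $u:A_{1,\infty}\iso A_{2,\infty}$ such that $u\circ g=\varphi(g)\circ u$ for all $g\in\pi_1(X_1)$.
\end{thm}

\begin{proof}
Choose frames and identify the groups by $\varphi$. Achinger proved that a connected noetherian affinoid adic space over $\Q_p$ is a $K(\pi,1)$: the cohomology of every finite locally constant sheaf is the cohomology of the corresponding module over the fundamental group (\cite{Ach}, \S6). Applied to the spaces $X_{i,H}$, this shows that the identification is cohomological. Proposition \ref{norm}, used in both directions, shows that the seminorms are equivalent. Existence follows from Proposition \ref{ring}, and uniqueness from Lemma \ref{rigid}(2).
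\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
By Lemma \ref{rigid}(1), isomorphisms $(k_1,X_1)\iso(k_2,X_2)$ correspond to ring isomorphisms between $\OO(X_1)$ and $\OO(X_2)$. Finite \'etale coverings of an affinoid correspond to finite \'etale algebras over its ring. So every such ring isomorphism lifts to $A_{1,\infty}\iso A_{2,\infty}$, uniquely up to $\pi_1(X_2)$. By Theorem \ref{precise}, the set of all these lifts is in bijection with $\Isom(\pi_1(X_1),\pi_1(X_2))$. Passing to the quotient by $\pi_1(X_2)$ gives the result.
\end{proof}

\begin{coro}
\begin{enumerate}
\item If two connected smooth affinoids of positive dimension have isomorphic tempered groups, they are isomorphic together with their base fields. In particular the tempered group of an affinoid annulus, and already its \'etale group, determines its length.
\item For the closed unit disc $D$ over $\C_p$,
$$\mathrm{Out}\,\pi_1(D)\simeq\mathrm{Aut}_{\C_p}(D)\rtimes\mathrm{Gal}(\overline{\Q}_p/\Q_p).$$
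\end{enumerate}
\end{coro}

\begin{proof}
The \'etale group is the profinite completion of the tempered group, so (1) follows from Theorem \ref{T1}. For (2), the isometric automorphisms of $\C_p$ form the group $\mathrm{Gal}(\overline{\Q}_p/\Q_p)$, and $D$ is defined over $\Q_p$.
\end{proof}

\subsection{Results on \'etale topoi}

\begin{proof}[Proof of Theorem \ref{T2}]
Identify the two topoi by the given equivalence. Call an object $V$ \emph{small} if, for $i=1,2$, it is represented by a connected, quasi-compact, separated space $V_i$, \'etale over $X_i$ and admitting a frame.

Open subsets are the subobjects of the final object, and finite \'etale coverings are the finite locally constant objects. So these notions agree on the two sides. A connected quasi-compact open set contained in an affinoid of $X_1$ and in an affinoid of $X_2$ is small, and such sets form a basis of the topology. A connected quasi-compact open subset of a finite \'etale covering of a small object is small. Every \'etale map is locally an open immersion into a finite \'etale covering of an open set (\cite{Hub}, 2.2.8). Hence the small objects generate the topos.

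Let $V$ be small. The spaces $V_1$ and $V_2$ have the same \'etale topos, so their fundamental groups are identified, and this identification is cohomological. Cover $V$ by finitely many connected open sets $W$ which are affinoid in $V_2$. They are small, and Proposition \ref{norm} applies to each of them, with the restricted frames. On either side, the seminorm of a character in $E_\infty$ for $V$ is the supremum of the seminorms of its pull-backs, over all $W$ and all lifts $W_\infty\to V_\infty$. Therefore $\|\cdot\|_2\leq C'\|\cdot\|_1$ for $V$. By symmetry the two seminorms are equivalent. Proposition \ref{ring} gives a map $\Phi_V$ and a ring isomorphism $u_V:\OO(V_1)\iso\OO(V_2)$.

Let $V'\to V$ be a morphism of small objects, lifted to the universal coverings. Pull-back of forms is continuous and commutes with $\chi\mapsto\omega^{(i)}_\chi$. By density it intertwines $\Phi_V$ and $\Phi_{V'}$. Non-zero forms have non-zero pull-back, so the identity $\Phi(a\alpha)=u(a)\Phi(\alpha)$ shows that it also intertwines $u_V$ and $u_{V'}$.

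By Lemma \ref{rigid}(1), the $u_V$ preserve norms and restrict to an isometry $k_1\iso k_2$, which is independent of $V$ by connectedness. They thus identify the two pairs of sheaves $(\OO,\OO^+)$, together with their topologies. These sheaves determine the valuations at all points. We obtain isomorphisms of adic spaces $V_1\simeq V_2$, natural in the small object $V$. For open $V$ they glue to an isomorphism $(k_1,X_1)\iso(k_2,X_2)$. It induces the given equivalence, since it does so on the generating subcategory of small objects.

Finally, suppose that an automorphism of $(k_1,X_1)$ induces an equivalence isomorphic to the identity. It preserves each connected affinoid open set and induces the trivial outer automorphism of its fundamental group. By Theorem \ref{T1}, it is the identity.
\end{proof}

\end{document}
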